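\documentclass[letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\sys}{{\rm sys}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fk}{{\mathfrak k}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
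\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{\Large\bf A Hodge index theorem for quaternionic hyperbolic manifolds with applications to the Sarnak--Xue bound for arbitrary cocompact lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a weighted Hodge index theorem on closed quaternionic hyperbolic manifolds of dimension $4n$. For $n\ge 3$ we deduce that every such manifold satisfies $b_2\ll_{n,\epsilon}\vol^{2/(2n+1)+\epsilon}$. The $\epsilon$ can be dropped among the finite covers of a fixed manifold. This is the bound conjectured by Sarnak and Xue for congruence covers, and we obtain it with no congruence hypothesis.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the growth of the second Betti number of closed manifolds $M=\Gamma\backslash X$, where $X$ is the quaternionic hyperbolic space of real dimension $4n\ge 8$ and $\Gamma$ is a torsion-free cocompact lattice in $G=\Sp(n,1)/\{\pm1\}$. Property (T) forces $b_1(M)=0$, so two is the first positive degree in which $M$ can have real cohomology. For $n\ge3$, the number $b_2(M)$ is the multiplicity $m(\pi,\Gamma)$ in $L^2(\Gamma\backslash G)$ of a single non-tempered representation $\pi$ (see Section \ref{harm-sec}).

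\subsection*{The Sarnak--Xue bound in degree two}

For an irreducible unitary representation $\tau$ of a semisimple group, let $p(\tau)$ be the infimum of the $p\ge2$ for which its $K$-finite matrix coefficients lie in $L^p$. Sarnak and Xue \cite{SX} conjectured that
\begin{equation}\label{SX-eqn}
m(\tau,\Gamma)\ll_\epsilon \vol(\Gamma\backslash G)^{2/p(\tau)+\epsilon}
\end{equation}
as $\Gamma$ runs through the principal congruence subgroups of a cocompact arithmetic lattice. The same bound is expected for all congruence subgroups \cite[Conjecture 1.1]{GK}. Our representation has $p(\pi)=2n+1$. We show that it satisfies (\ref{SX-eqn}) for all torsion-free cocompact lattices, congruence or not. Write $\sys(M)$ for the length of a shortest closed geodesic in $M$.

\begin{theorem}\label{main-thm}
Let $n\ge3$. There is a constant $C_n$ such that every closed quaternionic hyperbolic manifold $M$ of dimension $4n$ satisfies
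\[
b_2(M)\le C_n\big(1+\sys(M)^{-1}\big)^{\frac1n}\,\vol(M)^{\frac{2}{2n+1}}.
\]
For $n=2$ the same bound holds with $m(\pi,\Gamma)$ in place of $b_2(M)$.
\end{theorem}

\begin{corollary}\label{main-cor}
Let $n\ge3$.
\begin{enumerate}[label=(\roman*)]
\item If $M\to M_0$ is any covering of degree $N$ of a fixed closed quaternionic hyperbolic manifold of dimension $4n$, then $b_2(M)\ll_{M_0}N^{2/(2n+1)}$.
\item Every closed quaternionic hyperbolic manifold $M$ of dimension $4n$ and volume $V$ satisfies
$b_2(M)\ll_n V^{2/(2n+1)}\big(\log\log(V+20)\big)^{3/n}$.
\end{enumerate}
\end{corollary}

Sarnak and Xue proved their conjecture for $\SL_2(\R)$ and $\SL_2(\mathbb C)$ by counting lattice points. For cohomological representations, further cases were obtained from the theta correspondence by Cossutta and Marshall \cite{CM}, and from the endoscopic classification by Marshall and Shin \cite{MS}, Dalal and Gerbelli-Gauthier \cite{DG}, and Evra, Gerbelli-Gauthier and Gustafsson \cite{EGG}. For general congruence subgroups, Ab\'ert et al.\ \cite{ABB} save a small power of the volume. See Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} for arithmetic lattices with varying trace field.

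Much less is known for arbitrary finite covers. Gromov's bound $b_i(M)\ll\vol(M)$ always applies \cite{BGS}. The estimates of DeGeorge and Wallach \cite{DW}, and their quantitative rank one versions due to Di Cerbo and Stern \cite{DS}, improve on it when the injectivity radius is large. The injectivity radius need not grow in a sequence of covers, however, and the congruence hypothesis cannot be removed from (\ref{SX-eqn}) in general. By Lubotzky \cite{Lu}, there are closed real hyperbolic manifolds of every dimension whose fundamental groups map onto non-abelian free groups. These have covers in which $b_1$ grows linearly with the volume. Serre's conjecture on the congruence subgroup problem predicts many non-congruence lattices in $\Sp(n,1)$ as well, and Theorem \ref{main-thm} says that they cannot violate (\ref{SX-eqn}) in degree two.

\begin{remark}
The exponent has the correct order of magnitude in $n$. By Li's theta lifts \cite{Li}, $\pi$ is a component of an automorphic representation of a simply connected anisotropic form of $G$. At a split prime of norm $q$, the local component is an infinite-dimensional representation of $\Sp_{2n+2}$. The minimal nilpotent orbit has dimension $2n+2$, so the local character expansion gives $\gg q^{(n+1)k}$ independent vectors fixed by the $k$-th principal congruence subgroup. Hence $b_2\gg\vol^{1/(2n+3)}$ in the corresponding tower. We do not claim that $2/(2n+1)$ is best possible.
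\end{remark}

\begin{remark}
For $n\ge4$ one has $b_3(M)=0$, so Theorem \ref{main-thm} accounts for all cohomology in degrees one to three. We do not treat higher degrees or non-uniform lattices. For $n=2$ a second representation contributes to $H^2$, and we do not bound its multiplicity.
\end{remark}

\subsection*{A weighted inequality for determinants}

The proof of Theorem \ref{main-thm} uses no arithmetic. Its main ingredient is an inequality modelled on the theory of mixed volumes. Normalize the metric $g$ to have curvature in $[-4,-1]$. The unit quaternions $\Sp(1)$ act on each tangent space, and a quadratic form $B$ invariant under them has $n$ quaternionic eigenvalues. Let $\sigma_k(B)$ be their $k$-th elementary symmetric mean, and let $\det B=\sigma_n(B)$. To a function $f$ and to an $\Sp(1)$-invariant two-form $\omega$ we attach the invariant quadratic forms
\begin{equation}\label{AB-defn}
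A_f(\xi)=f\,g(\xi,\xi)+\frac18\sum_{q\in\{1,i,j,k\}}\nabla^2f(\xi q,\xi q),\qquad B_\omega(\xi)=|\iota_\xi\omega|^2.
\end{equation}
We write $\fint$ for the mean value over $M$.

\begin{theorem}\label{det-thm-intro}
Let $n\ge2$, let $\omega_1,\dots,\omega_m$ be closed $\Sp(1)$-invariant two-forms on $M$, and put $B=\sum B_{\omega_i}$. Let $W\ge0$ be a smooth function on $M$ with $A_W\ge0$. Then, for $1\le k\le n$,
\[
\fint W\sigma_k(B)\le 2^k\Big(\fint W\Big)\Big(\fint\sigma_1(B)\Big)^k.
\]
\end{theorem}

A more general version is Theorem \ref{det-thm}. It follows from a Hodge index theorem with weight $W$, which is Theorem \ref{index-thm}. The simplest case of the latter is Kostant's bound $\lambda_1(M)\ge8n$ \cite{Ko}.

Several of the tools have been used in other settings. The operator $f\mapsto A_f$ is Baston's operator \cite{Ba}, and its mixed determinants were studied by Alesker \cite{Al1,Al2}. The closedness condition of Section \ref{closed-sec} is the analogue of the HKT condition in hypercomplex geometry \cite{GP}. Our proof of the index theorem adapts the Bochner method by which Shenfeld and van Handel \cite{SvH} prove the Alexandrov--Fenchel inequality. An extra step is needed because $B_\omega$ is not known to be of the form $A_f$. The two inequalities that we draw from the index theorem are analogues of the Khovanskii--Teissier inequality and of its reverse form \cite{LX}.

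Here is how Theorem \ref{main-thm} follows. Put $b=m(\pi,\Gamma)$ and $V=\vol(M)$, and let $\bB$ be the sum of the $B_\omega$ over an orthonormal basis of the $\Sp(1)$-invariant harmonic two-forms. We compare two estimates for $\det\bB$. The first comes from the definiteness of certain cup product pairings, and reads
\begin{equation}\label{lower-intro}
\int_M\det\bB\gg Vb^n.
\end{equation}
For the second, we note that the function $\cosh^{-2}d(\cdot,y)$ on $M$ is a limit of admissible weights $W$ and has mean $O(V^{-1/(2n+1)})$. Near a typical point $y$, a bounded number of harmonic forms account for almost all of $\bB$. If $B'$ is their contribution, then Theorem \ref{det-thm-intro} gives
\begin{equation}\label{upper-intro}
\int_{d(x,y)\le1}\det B'\,dx\ll V^{\frac{2n}{2n+1}}.
\end{equation}
Summing (\ref{upper-intro}) over about $V$ balls and comparing with (\ref{lower-intro}) leads to $b^n\ll V^{2n/(2n+1)}$.

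\subsection*{Outline of the paper}

Section \ref{prelim-sec} contains the facts we need about the ball model, mixed discriminants and harmonic forms. In Section \ref{closed-sec} we introduce closed Hermitian forms and show that $A_f$ and $B_\omega$ are examples. The index theorem and Theorem \ref{det-thm-intro} are proved in Section \ref{index-sec}. Sections \ref{lower-sec} and \ref{upper-sec} establish (\ref{lower-intro}) and (\ref{upper-intro}), and Section \ref{proof-sec} combines them.

\section{Quaternionic hyperbolic manifolds}\label{prelim-sec}

Throughout, $n\ge2$, $M=\Gamma\backslash X$ is closed, and $V=\vol(M)$. Functions and forms are smooth and real unless we say otherwise. We put $\|\eta\|^2=\fint|\eta|^2$. Implied constants depend only on $n$ and on any subscripts.

\subsection{The ball model}

Regard $\HH^n$ as a right $\HH$-module with $\langle x,y\rangle=\sum\bar x_jy_j$. Let $X\subset\HH^n$ be the unit ball, with the metric
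\[
g_x(\xi,\xi)=\frac{|\xi|^2}{\varrho(x)}+\frac{|\langle x,\xi\rangle|^2}{\varrho(x)^2},\qquad \varrho(x)=1-|x|^2=\cosh^{-2}d(0,x).
\]
Affine quaternionic lines meet $X$ in totally geodesic four-dimensional subspaces of curvature $-4$. A sphere of radius $r$ has area $O(e^{(4n+2)r})$. We write $\cB(x,r)$ for a metric ball in $X$ and $v(r)$ for its volume.

The group $G$ acts by $x\mapsto(Ax+b)(cx+d)^{-1}$. The stabilizer of the origin is $K=\Sp(n)\Sp(1)$, acting by $\xi\mapsto A\xi q^{-1}$. The differential of any element of $G$ has the form $\xi\mapsto A'\xi q'$. Hence the group $\Sp(1)$ of right multiplications by unit quaternions is defined on each tangent space in a $G$-invariant, and therefore parallel, way. We call a tensor on $X$ or $M$ \emph{invariant} if it is fixed by this group at every point.

We use the customary index notation. A complexified tangent space is $E\otimes H$, where $E$ and $H$ are the standard representations of $\Sp(n)$ and $\Sp(1)$, of dimensions $2n$ and $2$. Latin indices refer to $E$, and Greek indices, with values $0,1$, refer to $H$. The metric is the product $\varepsilon_{ab}\varepsilon_{\alpha\beta}$ of the two symplectic forms. An invariant bilinear form can be written as $S_{ab}\varepsilon_{\alpha\beta}$. It is symmetric when $S_{ab}$ is skew, and skew when $S_{ab}$ is symmetric.

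\subsection{Hermitian forms and mixed discriminants}

A \emph{Hermitian form} is an invariant real symmetric bilinear form $B$, and we write $B(\xi)=B(\xi,\xi)$. In suitable orthonormal quaternionic coordinates $q_1,\dots,q_n$ on a tangent space, $B=\sum\lambda_j|q_j|^2$. We put
\[
\sigma_k(B)=\binom nk^{-1}\sum_{j_1<\dots<j_k}\lambda_{j_1}\cdots\lambda_{j_k},\qquad\det B=\sigma_n(B).
\]
The determinant is the Pfaffian of $B_{ab}$, normalized so that $\det g=1$. Its polarization is the mixed discriminant
\begin{equation}\label{D-defn}
D(B_1,\dots,B_n)=c\,\varepsilon^{a_1b_1\cdots a_nb_n}(B_1)_{a_1b_1}\cdots(B_n)_{a_nb_n},
\end{equation}
where $\varepsilon^{a_1\cdots b_n}$ is the volume tensor of $E$ and $c$ is a constant. With exponents denoting repeated arguments, $\sigma_k(B)=D(B^k,g^{n-k})$.

Any Hermitian form can be diagonalized simultaneously with a positive definite one. So $\det$ is a hyperbolic polynomial whose cone consists of the positive definite forms, and G\aa rding's theory \cite{Ga} gives the following.

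\begin{lemma}\label{Garding}
\begin{enumerate}[label=(\roman*)]
\item If $B_1,\dots,B_n\ge0$, then $D(B_1,\dots,B_n)\ge0$. The inequality is strict if $B_1\ne0$ and $B_2,\dots,B_n>0$.
\item Let $A>0$, and let $\bC=(C_1,\dots,C_{n-2})$ consist of positive definite forms. Then every Hermitian form $B$ satisfies
\[
D(B,B,\bC)\,D(A,A,\bC)\le D(B,A,\bC)^2.
\]
\end{enumerate}
\end{lemma}

In particular each $\sigma_k$ is monotone on the cone $B\ge0$.

For $q=i,j,k$ let $\kappa_q(\xi,\xi')=g(\xi q,\xi')$. The form $\Omega=\sum\kappa_q\wedge\kappa_q$ is the parallel four-form of Kraines \cite{Kr}. Orient each coordinate line so that the $\kappa_q$ are self-dual on it, and let $v_j$ be the volume form of the $j$-th line. We orient $M$ by $d\vol=v_1\wedge\dots\wedge v_n$. The top power of the Kraines form of any $\HH^m$ is a positive multiple of the volume form, and therefore
\begin{equation}\label{Kraines}
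v_1\wedge\dots\wedge v_k\wedge\Omega^{n-k}\ \text{ is a positive multiple of }d\vol\qquad(0\le k\le n).
\end{equation}
On a single line, the invariant two-forms are the anti-self-dual ones.

\begin{lemma}\label{wedge-lem}
Let $\omega$ be an invariant two-form. Then $0\le B_\omega\le|\omega|^2g$ and $\sigma_1(B_\omega)=|\omega|^2/2n$. Moreover, there are constants $c_k>0$ such that
\[
(-1)^k\omega^{2k}\wedge\Omega^{n-k}=c_k\,\sigma_k(B_\omega)\,d\vol\qquad(0\le k\le n).
\]
\end{lemma}

\begin{proof}
Invariant two-forms correspond to elements of $\mathfrak{sp}(n)$. After conjugating into a maximal torus, we have $\omega=\sum\theta_j\eta_j$, where $\eta_j$ is anti-self-dual on the $j$-th line and $\eta_j^2=-2v_j$. Then $B_\omega=\sum\theta_j^2|q_j|^2$ and $|\omega|^2=2\sum\theta_j^2$, which gives the first two claims.

The form $\omega^{2k}\wedge\Omega^{n-k}$ is a homogeneous polynomial of degree $2k$ in the $\theta_j$, and it has degree at most two in each of them. Invariance under the Weyl group makes it symmetric, and even in each variable. It is therefore a multiple of $\sigma_k(B_\omega)$. The coefficient of $\theta_1^2\cdots\theta_k^2$ is $(-1)^k(2k)!\,v_1\wedge\dots\wedge v_k\wedge\Omega^{n-k}$, and (\ref{Kraines}) determines the sign.
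\end{proof}

\subsection{Harmonic forms and cohomological representations}\label{harm-sec}

We recall what Matsushima's formula \cite[Chapter VII]{BW} and the classification of Vogan and Zuckerman \cite[Sections 3 and 4]{VZ} say about $M$. The weights of $\fp=E\otimes H$ are $\pm e_0\pm e_j$ for $1\le j\le n$, where $e_0$ belongs to $\Sp(1)$. A $\theta$-stable parabolic subalgebra $\fq$, with Levi factor $\fl$, is determined by a vector $t$ with $t_0\ge0$ and $t_1\ge\dots\ge t_n\ge0$. Let $R$ be the number of weights of $\fp$ that are positive on $t$, and let $\mu$ be their sum. Then:
\begin{itemize}
\item the space of complex harmonic forms on $M$ is a direct sum of contributions from the representations $A_\fq$ occurring in $L^2(\Gamma\backslash G)$;
\item the forms contributed by $A_\fq$ take values in the isotypic component of $\bigwedge\fp^*$ with highest weight $\mu$;
\item the multiplicity of this $K$-type in $\bigwedge^i\fp^*$ equals $\dim\big(\bigwedge^{i-R}(\fl\cap\fp)\big)^{\fl\cap\fk}$, and this is also the number of independent $i$-forms contributed by each copy of $A_\fq$.
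\end{itemize}

We let $\pi$ be the representation $A_\fq$ for $t=(0;1,0,\dots,0)$. By \cite[Theorem 6.16]{VZ}, its Langlands parameter is $2n-1$, while the half sum of the positive restricted roots is $2n+1$. Its matrix coefficients thus decay like $e^{-2r}$, so $p(\pi)=2n+1$. Let $\cH$ denote the space of invariant harmonic two-forms on $M$.

Part (iii) of the next proposition is a definiteness statement of the kind known in positive scalar curvature \cite{Fu}. The list of $K$-types behind it was extended to all compact quaternionic K\"ahler manifolds of negative scalar curvature by Semmelmann and Weingart \cite{SW}.

\begin{proposition}\label{harm-prop}
\begin{enumerate}[label=(\roman*)]
\item The harmonic projection of an invariant form is invariant.
\item We have $\dim\cH=m(\pi,\Gamma)$. If $n\ge3$, this number equals $b_2(M)$.
\item There is a constant $c>0$, depending only on $n$, such that every invariant harmonic form $\eta$ of degree $2k\le2n$ satisfies
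\[
(-1)^k\eta\wedge\eta\wedge\Omega^{n-k}\ge c\,|\eta|^2\,d\vol.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The Hodge Laplacian is given by the Casimir operator, so it commutes with every $K$-equivariant projection of $\bigwedge\fp^*$. This proves (i).

Suppose that $t_0>0$. All the weights $e_0+e_j$ are positive on $t$, so $R\ge n$. The coefficient of $e_0$ in $\mu$ is
\[
2\,\#\{j\ge1:t_j<t_0\}+\#\{j\ge1:t_j=t_0\}.
\]
The $K$-type $\mu$ has $\Sp(1)$-fixed vectors only if this vanishes, that is, only if $t_n>t_0$. In that case we may replace $t_0$ by $0$ without changing the positive weights of $\fp$, and hence without changing $A_\fq$.

Now suppose that $t_0=0$, and that exactly $a$ of the $t_j$ are positive. The positive weights are $e_j\pm e_0$ for $j\le a$. Thus $R=2a$ and $\mu=\mu_a:=2e_1+\dots+2e_a$, and $\Sp(1)$ acts trivially on this $K$-type. The space $\fl\cap\fp$ is the complexification of $\HH^{n-a}$, and the invariants of $\fl\cap\fk$ in its exterior algebra are spanned by the powers of its Kraines form. So $\mu_a$ occurs only in the degrees $2a+4l$ with $0\le l\le n-a$, and exactly once in each. Degree two arises only from $a=1$, which proves (ii).

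It also follows that the form $\eta$ in (iii) takes values in the multiplicity-free sum of the $K$-types $\mu_a\subset\bigwedge^{2k}\fp^*$ with $k=a+2l$. On this sum, the sesquilinear form $(-1)^k\chi\wedge\bar\chi'\wedge\Omega^{n-k}$ is $K$-invariant. By Schur's lemma, it suffices to find one vector in each summand on which it is positive. Let $\zeta_j$ be the wedge product of the two covectors of weights $e_j\pm e_0$. This is a complex anti-self-dual form on the $j$-th line, and we scale it so that $\zeta_j\wedge\bar\zeta_j=-v_j$. Then $\chi=\zeta_1\wedge\dots\wedge\zeta_a\wedge\Omega^l$ has weight $\mu_a$ and is killed by the positive compact root vectors, and
\[
(-1)^k\chi\wedge\bar\chi\wedge\Omega^{n-k}=v_1\wedge\dots\wedge v_a\wedge\Omega^{n-a}.
\]
This is positive by (\ref{Kraines}).
\end{proof}

\section{Closed Hermitian forms}\label{closed-sec}

We call a field $B$ of Hermitian forms \emph{closed} if the antisymmetrization of $\nabla_{c\alpha}B_{ab}$ over $a,b,c$ vanishes. This is a linear, $G$-invariant condition. We first check it for the two forms defined in (\ref{AB-defn}). Note that $A_1=g$, and that $A_f-fg$ is half of the invariant part of $\nabla^2f$.

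\begin{lemma}\label{A-lem}
Let $h$ be a function on $X$, and let $\Delta_q$ be the Euclidean Laplacian in $q\in\HH$. Then
\begin{equation}\label{flat-eqn}
A_{\varrho h}(\xi)=\tfrac18\,\varrho(x)\,\Delta_q\,h(x+\xi q)\big|_{q=0}\qquad(\xi\in T_xX).
\end{equation}
In particular $A_\varrho=0$. Moreover, $A_f$ is closed for every function $f$.
\end{lemma}

\begin{proof}
Take $\xi$ of Euclidean length one. Write the line $\ell$ through $x$ in the direction $\xi$ as $\{x_0+\xi q\}$ with $\langle x_0,\xi\rangle=0$, and put $s^2=1-|x_0|^2$. On $\ell$ we have $\varrho=s^2-|q|^2$, and the induced metric is $\lambda^2|dq|^2$ with $\lambda=s/\varrho$. Let $\Delta_\ell={\rm div}\,{\rm grad}$ be the Laplacian of this metric. Since $\ell$ is totally geodesic,
\[
8A_f(\xi)=\lambda^2(\Delta_\ell+8)f.
\]
The scalar curvature of $\ell$ is $-48$, so $\Delta_\ell+8$ is the conformal Laplacian. Its transformation law in dimension four is $(\Delta_\ell+8)(\lambda^{-1}h)=\lambda^{-3}\Delta_qh$. These two formulas give (\ref{flat-eqn}).

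By homogeneity it is enough to check closedness at the origin, where $d\varrho$ and the Christoffel symbols vanish. Write $f=\varrho h$. By (\ref{flat-eqn}), at the origin $\nabla_{c\alpha}(A_f)_{ab}$ is a constant multiple of $\varepsilon^{\beta\gamma}\partial_{c\alpha}\partial_{a\beta}\partial_{b\gamma}h$. Partial derivatives commute, so the antisymmetrization of $\partial_{c\alpha}\partial_{a\beta}\partial_{b\gamma}h$ in $a,b,c$ is also antisymmetric in $\alpha,\beta,\gamma$. It vanishes because $\dim H=2$.
\end{proof}

\begin{lemma}\label{B-lem}
If $\omega$ is an invariant two-form with $d\omega=0$, then $B_\omega$ is closed.
\end{lemma}

\begin{proof}
Write $\omega=\omega_{ab}\varepsilon_{\alpha\beta}$ with $\omega_{ab}$ symmetric. The component of $d\omega=0$ with indices $(c0,a0,d1)$ reads $\nabla_{c0}\omega_{ad}=\nabla_{a0}\omega_{cd}$, and the same holds with $0$ and $1$ exchanged. So $\nabla_{c\alpha}\omega_{ad}$ is symmetric in $c$ and $a$. Up to a sign that depends on conventions, $(B_\omega)_{ab}=\varepsilon^{de}\omega_{ad}\omega_{be}$. The derivative of this expression is
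\[
\varepsilon^{de}(\nabla_{c\alpha}\omega_{ad})\,\omega_{be}+\varepsilon^{de}\omega_{ad}\,\nabla_{c\alpha}\omega_{be}.
\]
The first term is symmetric in $c,a$ and the second in $c,b$. Both are killed by antisymmetrization.
\end{proof}

Closedness is what allows us to integrate by parts.

\begin{lemma}\label{parts-lem}
Let $B_2,\dots,B_n$ be closed Hermitian forms on $M$. There is a symmetric tensor $T$ such that
\[
D(A_f,B_2,\dots,B_n)={\rm div}(T\,df)+D(g,B_2,\dots,B_n)f
\]
for all $f$, and $T$ is positive definite if all the $B_i$ are. In particular,
\begin{equation}\label{sym-eqn}
\fint f_1\,D(A_{f_2},B_2,\dots,B_n)=\fint f_2\,D(A_{f_1},B_2,\dots,B_n).
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{D-defn}), $D(A_f-fg,B_2,\dots,B_n)$ is the contraction of $\nabla^2f$ with
\[
T^{a\alpha,b\beta}=c'\,\varepsilon^{\alpha\beta}\,\varepsilon^{ab\,a_2b_2\cdots a_nb_n}(B_2)_{a_2b_2}\cdots(B_n)_{a_nb_n},
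\]
for a constant $c'$. Each term of the divergence $\nabla_{a\alpha}T^{a\alpha,b\beta}$ contains some $\nabla_{a\alpha}(B_i)_{a_ib_i}$ antisymmetrized over $a,a_i,b_i$. Hence $T$ is divergence-free, which gives the formula.

For a real covector $\zeta\ne0$ we have $T(\zeta,\zeta)=D(S,B_2,\dots,B_n)$, where $S(\xi)=\frac18\sum_q\zeta(\xi q)^2$. The form $S$ is non-zero and positive semidefinite, so Lemma \ref{Garding}(i) gives the positivity of $T$.
\end{proof}

\section{The weighted Hodge index theorem}\label{index-sec}

\begin{theorem}\label{index-thm}
Let $W>0$ be a function on $M$ with $A_W>0$, and let $\bC=(C_1,\dots,C_{n-2})$ consist of closed positive definite Hermitian forms. On the space of closed Hermitian forms, put
\[
Q(B,B')=\fint W\,D(B,B',\bC).
\]
If $Q(B',B')>0$, then $Q$ is negative semidefinite on the $Q$-orthogonal complement of $B'$. Equivalently,
\begin{equation}\label{reverse-CS}
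Q(B,B)\,Q(B',B')\le Q(B,B')^2\qquad\text{for every closed }B.
\end{equation}
\end{theorem}

\begin{proof}
It suffices to show that $Q$ is negative semidefinite on the orthogonal complement of $A_W$. Indeed, every plane meets this hyperplane, so $Q$ is then positive definite on no plane, and the theorem follows.

Define
\[
\cL f=D(A_f,A_W,\bC),\qquad \nu=\frac{\cL W}{W}>0,\qquad \cP f=\nu f-\cL f.
\]
By Lemma \ref{parts-lem}, $\cP$ is a self-adjoint elliptic operator with principal part $-{\rm div}(T\,df)$. Since $\cP W=0$, an integration by parts gives
\begin{equation}\label{ground-eqn}
\fint f\,\cP f=\fint W^2\,T\big(d(f/W),d(f/W)\big)\ge0.
\end{equation}
As $M$ is connected, the kernel of $\cP$ is $\R W$.

Let $B$ be closed with $Q(B,A_W)=0$. The function $\beta=D(B,A_W,\bC)$ then satisfies $\fint W\beta=0$. By the Fredholm alternative there is a smooth $f$ with $\cP f=\beta$. The form $\tilde B=B+A_f$ satisfies
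\[
D(\tilde B,A_W,\bC)=\beta+\cL f=\nu f,
\]
while $D(A_W,A_W,\bC)=\nu W$. Lemma \ref{Garding}(ii) therefore gives the pointwise bound $W\,D(\tilde B,\tilde B,\bC)\le\nu f^2$, and so
\begin{equation}\label{Bochner-eqn}
Q(\tilde B,\tilde B)\le\fint\nu f^2.
\end{equation}

We now expand the left side. The forms $B$ and $A_f$ are closed, so (\ref{sym-eqn}) lets us exchange $W$ and $f$:
\begin{align*}
Q(B,A_f)&=\fint f\,D(A_W,B,\bC)=\fint f\beta,\\
Q(A_f,A_f)&=\fint f\,D(A_W,A_f,\bC)=\fint f\cL f=\fint\nu f^2-\fint f\beta.
\end{align*}
Hence $Q(\tilde B,\tilde B)=Q(B,B)+\fint f\beta+\fint\nu f^2$. Together with (\ref{Bochner-eqn}) and (\ref{ground-eqn}), this yields
\[
Q(B,B)\le-\fint f\beta=-\fint f\,\cP f\le0.\qedhere
\]
\end{proof}

\begin{remark}
Take $W=1$, all $C_i=g$, and $B=A_u$ for a non-constant Laplace eigenfunction $u$ with eigenvalue $-\lambda$. Then $Q(B,g)=0$ and $Q(B,B)=(1-\lambda/8n)\|u\|^2$. So the theorem contains Kostant's inequality $\lambda\ge8n$.
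\end{remark}

\begin{theorem}\label{det-thm}
Let $B\ge0$ be a closed Hermitian form on $M$, and let $W\ge0$ satisfy $A_W\ge0$. Put $w=\fint W$ and $\tau=\fint\sigma_1(B)$. Then
\[
\fint W\sigma_k(B)\le w\,(2\tau)^k\qquad(1\le k\le n).
\]
\end{theorem}

\begin{proof}
Replacing $W$ by $W+\epsilon$ and $B$ by $B+\epsilon g$, we may assume that $W$, $A_W$ and $B$ are strictly positive. Put $a_k=\fint W\sigma_k(B)>0$, so that $a_0=w$. For $1\le k\le n-1$, apply (\ref{reverse-CS}) with $B'=g$ and $\bC=(B^{k-1},g^{n-k-1})$. This gives $a_{k+1}a_{k-1}\le a_k^2$. Therefore $a_k\le w\,(a_1/w)^k$, and it remains to prove that $a_1\le2w\tau$.

For this we use Theorem \ref{index-thm} again, now with weight $1$ and $\bC=(g^{n-2})$. Call the resulting form $Q_1$. By (\ref{sym-eqn}) and $g=A_1$,
\[
Q_1(g,g)=1,\qquad Q_1(B,g)=\tau,\qquad Q_1(A_W,g)=w,\qquad Q_1(A_W,B)=a_1.
\]
So $B^0=B-\tau g$ and $A^0=A_W-wg$ lie in the orthogonal complement of $g$, where $-Q_1$ is positive semidefinite. By Lemma \ref{Garding}(i), $Q_1(B,B)$ and $Q_1(A_W,A_W)$ are non-negative. This means that
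\[
-Q_1(B^0,B^0)\le\tau^2,\qquad -Q_1(A^0,A^0)\le w^2.
\]
The Cauchy--Schwarz inequality for $-Q_1$ now gives $a_1=w\tau+Q_1(A^0,B^0)\le2w\tau$.
\end{proof}

Theorem \ref{det-thm-intro} follows from this and Lemma \ref{B-lem}.

\section{Bounds for the second Betti number}\label{Betti-sec}

Let $b=\dim\cH$, which we may assume to be positive. Let $\omega_1,\dots,\omega_b$ be a basis of $\cH$ that is orthonormal for $\|\cdot\|$, and put
\[
\bB=\sum_{i=1}^bB_{\omega_i}.
\]
This closed Hermitian form does not depend on the choice of orthonormal basis, and $\fint\sigma_1(\bB)=b/2n$. Theorem \ref{det-thm} with $W=1$ gives
\begin{equation}\label{sigma-upper}
\fint\sigma_k(\bB)\ll b^k\qquad(0\le k\le n).
\end{equation}

\subsection{Lower bounds using cup products}\label{lower-sec}

\begin{proposition}\label{lower-prop}
We have $\fint\det\bB\gg b^n$.
\end{proposition}

\begin{proof}
We begin with a single non-zero $\omega\in\cH$. Put $P_k=\fint\sigma_k(B_\omega)$, and let $\eta_k$ be the harmonic projection of the closed invariant form $\omega^k$. By Proposition \ref{harm-prop}(i), $\eta_k$ is invariant. Lemma \ref{wedge-lem}, Stokes' theorem and Proposition \ref{harm-prop}(iii) give
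\[
c_kP_k=\frac{(-1)^k}{V}\int_M\eta_k\wedge\eta_k\wedge\Omega^{n-k}\gg\|\eta_k\|^2\qquad(0\le k\le n).
\]
For $2\le k\le n$, we can also write $\omega^{2k-2}=\omega^k\wedge\omega^{k-2}$. This gives
\[
c_{k-1}P_{k-1}=\frac{(-1)^{k-1}}{V}\int_M\eta_k\wedge\eta_{k-2}\wedge\Omega^{n-k+1}\ll\|\eta_k\|\,\|\eta_{k-2}\|.
\]
Hence $P_{k-1}^2\ll P_kP_{k-2}$. Since $P_0=1$ and $P_1=\|\omega\|^2/2n$, induction shows that $P_k>0$ and $P_k/P_{k-1}\gg\|\omega\|^2$. Thus
\begin{equation}\label{single-lower}
\fint\det B_\omega\gg\|\omega\|^{2n}.
\end{equation}

Now let $\omega=\sum s_i\omega_i$, where the $s_i$ are independent random signs. Then $\|\omega\|^2=b$ and ${\mathbb E}\,B_\omega=\bB$. Fix a point of $M$ and $\epsilon>0$. Let $Z$ be the mean of the eigenvalues of $B_\omega$ relative to the positive definite form $\bB+\epsilon g$ at this point. The inequality of arithmetic and geometric means gives
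\[
\det B_\omega\le Z^n\det(\bB+\epsilon g).
\]
The variable $Z$ is a sum of squares of linear forms in the $s_i$, and ${\mathbb E}\,Z\le1$. So ${\mathbb E}\,Z^n\ll1$, by the inequalities of Minkowski and Khintchine. Letting $\epsilon\to0$, we obtain ${\mathbb E}\det B_\omega\ll\det\bB$ at every point. We average this over $M$ and apply (\ref{single-lower}).
\end{proof}

\subsection{Upper bounds using weights}\label{upper-sec}

\begin{proposition}\label{upper-prop}
Let $B\ge0$ be a closed Hermitian form on $M$, and let $y\in M$. Then
\[
\int_{\{x\in M:\,d(x,y)\le1\}}\det B\ll V^{\frac{2n}{2n+1}}\Big(\fint\sigma_1(B)\Big)^n.
\]
\end{proposition}

\begin{proof}
Choose a lift $\tilde y\in X$, and put $u_\gamma=\cosh^{-2}d(\cdot,\gamma\tilde y)$ for $\gamma\in\Gamma$. Each $u_\gamma$ is a translate of $\varrho$, so $A_{u_\gamma}=0$ by Lemma \ref{A-lem}. For $s>2n+1$ define
\[
W_s=\Big(\sum_{\gamma\in\Gamma}u_\gamma^s\Big)^{1/s}.
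\]
As a function on $\Sp(n,1)$, $1/\varrho$ is a quadratic form in the matrix entries that is comparable to the squared norm of the matrix. It follows that $|\nabla^ju_\gamma|\ll_ju_\gamma$. So the series converges locally uniformly with all its derivatives, and $W_s$ is a smooth positive function on $M$. Writing $p_\gamma=(u_\gamma/W_s)^s$ and $\alpha_\gamma=d\log u_\gamma$, we compute
\[
\frac{\nabla^2W_s}{W_s}=\sum_\gamma p_\gamma\frac{\nabla^2u_\gamma}{u_\gamma}+(s-1)\Big(\sum_\gamma p_\gamma\alpha_\gamma^2-\big(\sum_\gamma p_\gamma\alpha_\gamma\big)^2\Big).
\]
Since $\sum p_\gamma=1$, the last bracket is positive semidefinite. Therefore
\[
A_{W_s}/W_s\ge\sum p_\gamma A_{u_\gamma}/u_\gamma=0,
\]
and Theorem \ref{det-thm} applies to $W_s$. As $s\to\infty$, the functions $W_s$ decrease to $W=\cosh^{-2}d(\cdot,y)$, where $d$ is now the distance in $M$. By dominated convergence,
\[
\int_MW\det B\le2^n\Big(\int_MW\Big)\Big(\fint\sigma_1(B)\Big)^n.
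\]

We have $W\gg1$ on the unit ball around $y$, so it remains to show that $\int_MW\ll V^{2n/(2n+1)}$. This is clear if $V\le1$. Otherwise we split the integral at distance $r$ from $y$, and bound the inner part by the corresponding integral in $X$:
\[
\int_MW\ll\int_0^re^{-2t}e^{(4n+2)t}\,dt+Ve^{-2r}\ll e^{4nr}+Ve^{-2r}.
\]
The choice $e^{(4n+2)r}=V$ finishes the proof.
\end{proof}

To reduce to a small number of harmonic forms near a given point, we use the following standard estimate.

\begin{lemma}\label{Taylor-lem}
There are $r_0\in(0,1)$ and $C_0>0$, depending only on $n$, with the following property. Let $\omega$ be a harmonic two-form on $X$ whose derivatives of order less than $k$ vanish at $z$. Then
\[
\sup_{\cB(z,r_0)}|\omega|^2\le C_04^{-k}\int_{\cB(z,1)}|\omega|^2.
\]
\end{lemma}

\begin{proof}
We may take $z=0$. The coefficients of $\omega$ solve a fixed elliptic system with real analytic coefficients. By \cite{MN} they are analytic, with
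\[
|\partial^I\omega(0)|\le C^{|I|+1}I!\,\|\omega\|_{L^2(\cB(0,1))}
\]
for every multi-index $I$. On a small enough ball, the Taylor terms of degree $l$ therefore contribute $O(2^{-l})\|\omega\|_{L^2(\cB(0,1))}$. We sum over $l\ge k$.
\end{proof}

\subsection{Proof of Theorem \ref{main-thm}}\label{proof-sec}

Decrease $r_0$ so that $2r_0$ is smaller than the Margulis constant of $X$. The elements of $\Gamma$ that move a given point by at most $2r_0$ then generate a virtually nilpotent group \cite{BGS}. This group is cyclic, because $M$ is closed and negatively curved. The $l$-th power of a non-trivial element moves every point by at least $|l|\,\sys(M)$. Hence each ball $\cB(z,r_0)$ maps to $M$ with multiplicity at most
\[
J=1+4\,\sys(M)^{-1}.
\]
We shall also use the identity
\begin{equation}\label{average-eqn}
\fint_M\Big(\int_{\cB(\tilde y,r)}F\Big)dy=v(r)\fint F
\end{equation}
for a function $F$ on $M$, where $\tilde y\in X$ denotes any lift of $y$.

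Let $\delta\in(0,1)$ be a parameter, and define two functions on $M$ by
\[
e(y)=\int_{\cB(\tilde y,1)}\sum_{i=1}^b|\omega_i|^2,\qquad \cR=\sum_{l=0}^{n-1}\binom nl(\delta b)^{n-l}\sigma_l(\bB).
\]
By (\ref{average-eqn}) we have $\fint e=v(1)b$, and by (\ref{sigma-upper}) we have $\fint\cR\ll\delta b^n$. In view of Proposition \ref{lower-prop}, we can fix $\delta$, depending only on $n$, so that
\begin{equation}\label{net-lower}
\fint(\det\bB-\cR)\gg b^n.
\end{equation}

Now fix $y\in M$, and let $k$ be the least positive integer with $C_04^{-k}e(y)\le\delta b$. Let $\cH''\subset\cH$ be the space of forms whose derivatives of order less than $k$ vanish at $y$, and let $\cH'$ be its orthogonal complement. Since $k\ll\log(2+e(y)/b)$ and $\dim\cH'\ll k^{4n}$, we have
\begin{equation}\label{dim-eqn}
(\dim\cH')^n\ll1+e(y)/b.
\end{equation}
Write $\bB=B'+B''$, where $B'$ and $B''$ are formed from orthonormal bases of $\cH'$ and $\cH''$. We apply Lemma \ref{Taylor-lem} to each basis vector of $\cH''$ and add the results. With Lemma \ref{wedge-lem}, this shows that $B''\le\delta b\,g$ on $\cB(\tilde y,r_0)$. Since also $B'\le\bB$, on this ball we have
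\[
\det\bB\le\det(B'+\delta b\,g)=\sum_{l=0}^n\binom nl(\delta b)^{n-l}\sigma_l(B')\le\det B'+\cR.
\]
The form $B'$ is closed and positive semidefinite on all of $M$, and $\fint\sigma_1(B')=\dim\cH'/2n$. Proposition \ref{upper-prop} and (\ref{dim-eqn}) therefore give
\[
\int_{\cB(\tilde y,r_0)}(\det\bB-\cR)\le J\int_{\{x\in M:\,d(x,y)\le1\}}\det B'\ll J\,V^{\frac{2n}{2n+1}}\Big(1+\frac{e(y)}b\Big).
\]
The two outer expressions are continuous functions of $y$. Averaging them over $M$, and using (\ref{average-eqn}) and (\ref{net-lower}), we arrive at
\[
b^n\ll J\,V^{\frac{2n}{2n+1}}.
\]
By Proposition \ref{harm-prop}(ii), this is Theorem \ref{main-thm}. \qed

\begin{proof}[Proof of Corollary \ref{main-cor}]
Part (i) is immediate, because the systole does not decrease in a covering.

For (ii), we recall the standard lower bound for the systole of an arithmetic manifold. The lattice $\Gamma$ is arithmetic by Corlette \cite{Co} and Gromov--Schoen \cite{GS}. It thus lies in the group of $F$-points of an adjoint group over a totally real field $F$, and this group is compact at all real places but one. The degree $d$ of $F$ satisfies $d\ll\log(V+20)$ \cite[Section 3.3]{Be}.

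Let $\gamma\in\Gamma$ have translation length $\ell>0$. Its characteristic polynomial on the Lie algebra, viewed as a rational vector space, is monic and integral of degree $d\dim G$. The compact places contribute only roots of modulus one, so its Mahler measure is $e^{(4n+2)\ell}$. Dobrowolski's theorem \cite{Do} implies that a monic integral polynomial of degree $m$ has logarithmic Mahler measure either $0$ or $\gg(\log3m)^{-3}$. Hence $\sys(M)\gg(\log\log(V+20))^{-3}$, and (ii) follows from Theorem \ref{main-thm}.
\end{proof}

\end{document}
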